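\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}{Problem}
\renewcommand{\theprob}{\Alph{prob}}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\f}{\mathfrak}
\newcommand{\bb}{\mathbb}
\newcommand{\op}{\operatorname}
\newcommand{\WF}{\op{WF}}
\newcommand{\pr}{\op{pr}}
\newcommand{\Ad}{\op{Ad}}
\newcommand{\Supp}{\op{Supp}}
\newcommand{\supp}{\op{supp}}
\newcommand{\cs}{\op{cs}}
\newcommand{\rk}{\op{rk}}
\newcommand{\dalg}{d_{\mathrm{alg}}}
\newcommand{\dan}{d_{\mathrm{an}}}
\newcommand{\reg}{\mathrm{reg}}

\title[Continuous spectrum of $p$-adic branching laws]
{Continuous spectrum and discrete decomposability of restrictions
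for $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H\subset G$ be any pair of connected reductive groups over a $p$-adic
field, and $\pi$ an irreducible smooth representation of $G$.
We determine the number of continuous parameters in the restriction
$\pi|_H$: the dimension of its support in the Bernstein variety equals the
largest dimension of certain split torus orbits in the wave front set of
$\pi$. For unitary $\pi$, the same number is the dimension of the
continuous spectrum.

It follows that analytic and algebraic discrete decomposability are
equivalent, and we characterize them by wave front sets and by Jacquet
modules. As applications, we classify the symmetric pairs of type $D$ and
$E$ for which a minimal representation decomposes discretely, and the
simply connected simple groups having a discretely decomposable tensor
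product of two infinite-dimensional irreducible representations.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the size of the continuous spectrum in
branching laws for $p$-adic reductive groups.

Let us first describe the question for unitary representations.
Suppose that $H\subset G$ are connected reductive groups over a finite
extension $F$ of $\bb{Q}_p$. Let $\widehat\pi$ be an irreducible unitary
representation of $G$, and $\pi$ its space of smooth vectors. Then
\begin{equation}\label{eq:int}
\widehat\pi|_H\simeq\int^\oplus_{\widehat H}m(\sigma)\,\sigma\,d\mu(\sigma).
\end{equation}
The cuspidal support is a finite-to-one map $\cs$ from the irreducible
representations of $H$ to the Bernstein variety $\Omega(H)$, which is a
countable union of complex algebraic varieties.
We say that a subset of $\Omega(H)$ has dimension $\le d$ if it is covered by
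countably many subvarieties of dimension $\le d$.
The number of continuous parameters can now be defined in two ways:
\begin{itemize}
\item $\dan(\pi|_H)$ is the least dimension of a subset of $\Omega(H)$ that
carries the measure $\cs_*\mu$;
\item $\dalg(\pi|_H)$ is the dimension of the set of cuspidal supports of all
irreducible subquotients of the smooth representation $\pi|_H$.
\end{itemize}
The first number vanishes exactly when \eqref{eq:int} is a Hilbert direct sum.
The second makes sense without unitarity. It vanishes exactly when $\pi|_H$ is
\emph{discretely decomposable}, that is, a union of subrepresentations of
finite length.

\begin{prob}\label{prob:a}
Compute $\dan(\pi|_H)$ and $\dalg(\pi|_H)$. In particular, when are they zero?
\end{prob}

For real groups, discrete decomposability was introduced and developed by
Kobayashi \cite{Ko94,Ko98a,Ko98b}, who also conjectured that its analytic and
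algebraic versions agree \cite{Ko00}.
Kitagawa \cite{Ki26} recently characterized the algebraic version, for linear
real groups, by wave front sets. In \cite{Ki24} he defined a real counterpart
of $\dalg$, bounded it from below by means of the associated variety, and
proved equality for symmetric subgroups of real rank one.
Over $p$-adic fields the continuous spectrum is understood in particular
settings, such as $GL_{n+1}\downarrow GL_n$ through derivatives \cite{BZ}, or
spherical varieties \cite{SV}. We know of no earlier answer to
Problem~\ref{prob:a} for general triples $(G,H,\pi)$.

Our main result, Theorem~\ref{main}, solves Problem~\ref{prob:a} for all
$(G,H,\pi)$ and all $p$.
Let $\WF(\pi)\subset\f{g}$ be the wave front set of $\pi$, and
$\pr:\f{g}\to\f{h}$ the projection. For $\xi\in\f{h}$ with semisimple part
$\xi_s$, let $A(\xi)$ be the maximal split torus in the center of
$Z_H(\xi_s)$. Then
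\begin{equation}\label{eq:main}
\dalg(\pi|_H)=\max_{y\in\WF(\pi)}\dim\Ad(A(\pr y))y,
\end{equation}
and this is also $\dan(\pi|_H)$ if $\pi$ is unitary.
The two sides of \eqref{eq:main} are of a different nature. The left side
counts unramified twists, which no compact subgroup can detect, while the right
side depends only on the restriction of $\pi$ to an arbitrarily small compact
open subgroup.

The vanishing of \eqref{eq:main} is analyzed in Theorem~\ref{dd}.
Among the consequences are the following.
\begin{itemize}
\item If \eqref{eq:int} has no continuous spectrum, then $\pi|_H$ is an
algebraic direct sum of irreducible representations. This is the $p$-adic form
of the conjecture of Kobayashi mentioned above.
\item The restriction is discretely decomposable if and only if every Jacquet
module of $\pi$ for $H$ coincides with the corresponding one for $G$.
\item For symmetric pairs, discretely decomposable restrictions are admissible.
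\item Cusp forms restrict to cusp forms as soon as one non-archimedean local
component is discretely decomposable.
\end{itemize}

These results allow us to take up the question which Kobayashi and Oshima
\cite{KO} answered for real symmetric pairs.

\begin{prob}\label{prob:b}
For which symmetric pairs $(G,H)$ does some infinite-dimensional irreducible
representation of $G$ restrict discretely to $H$?
\end{prob}

Theorem~\ref{class} gives the answer for groups of type $D$ and $E$ that have a
minimal representation; we do not treat simple groups of the other types.
Tensor products are settled for all types in Theorem~\ref{tensor}.
The role of the real groups of Hermitian type is played by $SL_2(D)$ and by the
symplectic, special unitary and quaternionic Hermitian groups.

The article is arranged as follows.
Sections~\ref{sec:pre} and \ref{sec:wf} collect what we need on the Bernstein
variety and on wave front sets.
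In Section~\ref{sec:cont} we prove \eqref{eq:main} by two independent arguments.
For the lower bound, a point of $\WF(\pi)$ gives a vector and commuting unitary
Hecke operators whose spectral measure is the Haar measure of a torus. Here we
adapt the Heisenberg group technique of \cite{MW} and the Hecke algebra methods
of \cite{HM,BK}.
For the upper bound, Fourier analysis on unipotent radicals in the manner of
\cite{BZ} shows that a $d$-dimensional family in the spectrum can be twisted by
arbitrarily ramified characters in $d$ independent directions. These twists are
visible in the wave front set.
Discrete decomposability is the topic of Section~\ref{sec:dd}, and
Sections~\ref{sec:class} and \ref{sec:tensor} deal with Problem~\ref{prob:b}.

\section{Preliminaries}\label{sec:pre}

Let $\f{o}$ be the ring of integers of $F$ and $\varpi$ a uniformizer.
We fix a character $\psi$ of $F$ such that $\f{o}$ is the largest fractional
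ideal in its kernel.
Algebraic groups and cocharacters are defined over $F$, and the same letter
denotes a group and its $F$-points. Smooth representations are assumed to have
at most countable dimension.

Fix a faithful algebraic representation of $G$ and put $(X,Y)=\op{tr}XY$.
This form is non-degenerate on the Lie algebra of every reductive subgroup, and
positive definite on the cocharacters of a split torus.
We use it to identify $\f{g}$ with its dual and to define
$\pr:\f{g}=\f{h}\oplus\f{h}^\perp\to\f{h}$. Note that
\begin{equation}\label{eq:nil}
(X,Y)=0\quad\text{if $Y$ is nilpotent and $[X,Y]=0$.}
\end{equation}
For a connected reductive subgroup $R$, let $A_R$ be the maximal split torus in
its center. Then $\f{r}$ is the orthogonal sum of $\f{a}_R$, the Lie algebra of
the maximal anisotropic central torus, and $[\f{r},\f{r}]$.

Let $\Lambda=\Lambda_\f{h}\oplus\Lambda'$ be an $\f{o}$-lattice in
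$\f{h}\oplus\f{h}^\perp$. Dual lattices are marked by an asterisk.
For large $n$, the sets $G_n=\exp(\varpi^n\Lambda)$ and
$H_n=\exp(\varpi^n\Lambda_\f{h})$ are compact open subgroups of $G$ and $H$.
We shall freely use the following consequences of the Campbell--Hausdorff
formula. There is a constant $c$ such that, for $n\ge m\gg0$,
$X\in\varpi^m\Lambda$ and $Y\in\varpi^n\Lambda$, we have
\begin{equation}\label{eq:ch}
\log(e^Xe^Y)\equiv X+Y+\tfrac12[X,Y],\qquad \Ad(e^X)Y\equiv Y+[X,Y]
\end{equation}
modulo $\varpi^{2m+n-c}\Lambda$, and $e^XG_n=G_ne^X=\exp(X+\varpi^n\Lambda)$.
Suppose that $M$ is a Levi subgroup of $H$, and that
$\Lambda_\f{h}=\bigoplus_\gamma\Lambda_\gamma$ is graded by the weights of
$A_M$, including $\gamma=0$. Then $H_n$ is the product, in any order, of the
sets $\exp(\varpi^n\Lambda_\gamma)$. Thus it has an Iwahori factorization for
each parabolic subgroup with Levi factor $M$. We put $M_n=H_n\cap M$.

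For a parabolic subgroup $P=MU$ of $H$, we write $i_P$ and $r_P$ for the
normalized induction and Jacquet functors, and $\iota:\Omega(M)\to\Omega(H)$ for
the natural map.
The group $\widehat{A}_M$ of smooth characters $A_M\to\bb{C}^\times$ is a
disjoint union of complex tori, and the central character gives a morphism
$\omega:\Omega(M)\to\widehat{A}_M$, $\tau\mapsto\omega_\tau$.
A component of $\Omega(M)$ is \emph{cuspidal} if its points are supercuspidal
representations of $M$.
For a smooth representation $V$, let $\Supp V$ be the set of cuspidal supports
of its irreducible subquotients.

\begin{fact}[see \cite{Be} and {\cite[Chapter VI]{Re}}]\label{bern}
\leavevmode
\begin{enumerate}
\item The morphism $\iota$ is finite, and $\omega$ is finite on each cuspidal
component. Each component of $\Omega(H)$ is the image of a cuspidal component of
some $\Omega(M)$.
\item If $\sigma$ is irreducible and $\cs(\sigma)=\iota(\tau)$ with $\tau$ a
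supercuspidal representation of $M$, then $\sigma$ embeds in $i_P\tau$ for some
$P$ with Levi factor $M$.
\item If $V$ is finitely generated, then $\Supp V$ is the zero set of the
annihilator of $V$ in the Bernstein center, and it meets finitely many
components. Each of its points is the cuspidal support of an irreducible
quotient of $V$. It is finite if and only if $V$ has finite length.
\item $\iota(\Supp r_PV)\subset\Supp V$ for every smooth $V$.
\end{enumerate}
\end{fact}

Thus $\Supp V$ is always a countable union of closed subvarieties, and $V$ is
discretely decomposable if and only if $\Supp V$ is countable.
We often use that an irreducible complex variety covered by countably many
closed subvarieties lies in one of them.

For a smooth $A_M$-module $V$, let $\supp V\subset\widehat{A}_M$ be the union of
the zero sets $\mathcal{Z}(v)$ of the ideals $\op{Ann}_{\bb{C}[A_M]}(v)$,
$v\in V$. In a short exact sequence, $\supp$ of the middle term is the union of
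the other two. If $V$ is a representation of $M$ generated by $v$, then
Fact~\ref{bern} (3) gives
\begin{equation}\label{eq:zero}
\mathcal{Z}(v)=\text{the Zariski closure of }\omega(\Supp V).
\end{equation}

\begin{lem}\label{wall}
Let $P$ and $P'$ be adjacent parabolic subgroups with Levi factor $M$, separated
by a root $\gamma$ of $A_M$. Let $\gamma^\vee\ne0$ be a cocharacter of $A_M$
orthogonal to $\ker\gamma$. For $\tau$ in a given cuspidal component of
$\Omega(M)$, we have $i_P\tau\simeq i_{P'}\tau$ unless
$\omega_\tau(\gamma^\vee(\varpi))$ lies in a certain finite set.
\end{lem}

\begin{proof}
Let $M_\gamma$ be the centralizer of $(\ker\gamma)^\circ$ in $H$.
The representations of $M_\gamma$ induced from $\tau$ through $P\cap M_\gamma$
and $P'\cap M_\gamma$ have the same composition factors, so it suffices that
they be irreducible. By generic irreducibility \cite[VI.8.5]{Re}, the closure of
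the reducibility locus is a proper subvariety. It is stable under unramified
characters of $M_\gamma$, whose orbits have codimension one. Hence it is a
finite union of such orbits, and $\omega_\tau(\gamma^\vee(\varpi))$ is constant
on each of them.
\end{proof}

\section{Wave Front Sets of Smooth Representations}\label{sec:wf}

From now on $\pi$ is an irreducible smooth representation of $G$.
Each of the finitely many nilpotent $G$-orbits $\bb{O}\subset\f{g}$ is stable
under multiplication by squares in $F^\times$, and its invariant measure
$\nu_\bb{O}$ is a Radon measure on $\f{g}$.

\begin{fact}[local character expansion \cite{Ho,HC}]\label{lce}
There are constants $c_\bb{O}$ such that
$\op{tr}\pi(f\circ\log)=\sum_\bb{O}c_\bb{O}\nu_\bb{O}(\widehat f)$ for all
$f\in C_c^\infty(\f{g})$ supported in a fixed neighborhood of $0$.
Here $\widehat f(y)=\int f(X)\psi((y,X))\,dX$.
\end{fact}

The \emph{wave front set} $\WF(\pi)$ is the closure, in the $p$-adic topology,
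of the union of the orbits with $c_\bb{O}\ne0$. We call such an orbit
\emph{maximal} if it does not lie in the closure of another one.

Put $\psi_y(e^X)=\psi((y,X))$. Suppose that $L$ is a small lattice, that
$\exp L$ is a group, and that $\psi_y$ is a character of it. Applying
Fact~\ref{lce} to the corresponding idempotent, we obtain
\begin{equation}\label{eq:mult}
\dim\op{Hom}_{\exp L}(\psi_y,\pi)=\sum_\bb{O}c_\bb{O}\,\nu_\bb{O}(y+L^*).
\end{equation}
This use of the character expansion goes back to Howe \cite{Ho}; see also
\cite{MW}.

\begin{lem}\label{howe}
\leavevmode
\begin{enumerate}
\item Let $y$ lie in a maximal orbit, and let $k\ge0$ satisfy
$\varpi^k(y,[\Lambda,\Lambda])\subset2\f{o}$. For large $n$, the function
$\psi_{\varpi^{-2n}y}$ is a $G_n$-invariant character of $G_{n+k}$, and it
occurs in $\pi$.
\item For all large $m$, if $\xi\in\f{h}$ and $\psi_\xi$ is a character of $H_m$
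occurring in $\pi$, then $\xi\in\pr(\WF(\pi))+\varpi^{-m}\Lambda_\f{h}^*$.
\item If $\WF(\pi)\cap\f{h}^\perp=\{0\}$, then $\pi|_H$ is admissible.
In particular, $\pi$ is finite-dimensional if $\WF(\pi)=\{0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first assertion follows from \eqref{eq:ch}. For large $n$, the set
$\varpi^{-2n}(y+\varpi^{n-k}\Lambda^*)$ meets exactly one orbit with
$c_\bb{O}\ne0$. Hence \eqref{eq:mult} is non-zero.

(2) Choose $N\ge m$ so large that $G_N$ fixes an eigenvector and
$(\xi,\varpi^N\Lambda)\subset\f{o}$. Put
$L=\varpi^m\Lambda_\f{h}\oplus\varpi^N\Lambda'$. The group $\exp L=H_mG_N$ acts
on the eigenvector by $\psi_\xi$. By \eqref{eq:mult}, $\WF(\pi)$ meets
$\xi+L^*$, and we apply $\pr$.

(3) The set $\WF(\pi)\cap\pr^{-1}(\varpi^{-m}\Lambda_\f{h}^*)$ is compact.
Otherwise an unbounded sequence in it, rescaled by squares, would accumulate at
a non-zero point of $\WF(\pi)\cap\f{h}^\perp$. By \eqref{eq:mult} with $y=0$,
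$\dim\pi^{H_mG_N}$ is bounded as $N\to\infty$.
\end{proof}

\begin{de}[split rank]
For $\xi\in\f{h}$, put $A(\xi)=A_R$ where $R=Z_H(\xi_s)$, and
$M(\xi)=Z_H(A(\xi))$. We define
\[
\rk_H(\pi)=\max_{y\in\WF(\pi)}\dim[\f{a}(\pr y),y].
\]
\end{de}

For a Levi subgroup $M$ of $H$, let $\f{m}_\reg$ be the set of $\xi\in\f{m}$ such
that $\op{ad}\xi$ is invertible on $\f{h}/\f{m}$.
If $\xi\in\f{m}_\reg$, then $Z_H(\xi_s)\subset M$ and so $A_M\subset A(\xi)$.
For $M=M(\xi)$ we have $\xi\in\f{m}_\reg$ and $A_M=A(\xi)$.
The action map $H\times\f{m}_\reg\to\f{h}$ is a submersion. Therefore
\begin{equation}\label{eq:sub}
\xi_j\to\xi\in\f{m}_\reg\quad\Longrightarrow\quad
\Ad(h_j)\xi_j\in\f{m}_\reg\ \ (j\gg0)\text{ for some }h_j\to1\text{ in }H.
\end{equation}

\begin{lem}\label{geom}
Let $M$ be a Levi subgroup of $H$. The linear forms $(\xi,\cdot)|_{\f{a}_M}$ with
$\xi\in\f{m}\cap\overline{\pr(\WF(\pi))}$ lie in a finite union of subspaces of
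$\f{a}_M^*$ of dimension at most $\rk_H(\pi)$.
\end{lem}

\begin{proof}
Write $r=\rk_H(\pi)$, $R=Z_H(\xi_s)$, $A'=A(\xi)$ and $M'=M(\xi)$.
Since $A_M\subset R$, the tori $A_M$ and $A'$ commute, and so $A'\subset M$.
Conjugation by $M$ does not change the linear form. Hence we may assume that
$A'$ lies in a fixed maximal split torus of $M$, which leaves finitely many
possibilities for $M'$ and $A'$.

By \eqref{eq:sub}, $\xi=\lim\pr(y_j)$ with $y_j\in\WF(\pi)$ and
$\pr(y_j)\in\f{m}'_\reg$. The centralizer of $y_j$ in $\f{a}'$ has codimension at
most $r$. It is an intersection of kernels of weights, so it belongs to a finite
set, and we may assume that it is a fixed subspace $\f{b}$.
By \eqref{eq:nil}, $\xi$ is orthogonal to $\f{b}$.

Put $\f{t}=\f{a}_M+\f{a}'$. This is the Lie algebra of a split torus of $R$, so
$\f{t}\cap\f{a}'^\perp$ lies in $[\f{r},\f{r}]$ and is orthogonal to $\xi_s$.
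The nilpotent part of $\xi$ is orthogonal to $\f{t}$ by \eqref{eq:nil}.
Thus $(\xi,\cdot)$ vanishes on $\f{b}\oplus(\f{t}\cap\f{a}'^\perp)$, which is one
of finitely many subspaces of codimension at most $r$ in $\f{t}$.
The lemma follows by restriction to $\f{a}_M$.
\end{proof}

\section{Continuous Spectrum}\label{sec:cont}

We now state the main theorem.

\begin{thm}[dimension formula]\label{main}
Let $H\subset G$ be connected reductive groups over $F$, and $\pi$ an
irreducible smooth representation of $G$. Then $\dalg(\pi|_H)=\rk_H(\pi)$.
If $\pi$ is unitary, then also $\dan(\pi|_H)=\rk_H(\pi)$.
\end{thm}

The proof rests on two propositions. The first one will give the lower bounds.
Let $\mathcal{H}$ be the Hecke algebra of $H$ with its usual involution.

\begin{prop}\label{lower}
Let $r=\rk_H(\pi)$. There exist a parabolic subgroup $P=MU$ of $H$, a subgroup
$\Gamma'\simeq\bb{Z}^r$ of $A_M$, a self-adjoint idempotent $e\in\mathcal{H}$,
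and a homomorphism $a\mapsto u_a$ from $\Gamma'$ to the unitary group of
$e\mathcal{H}e$, with the following properties.
\begin{enumerate}
\item There is a character $\kappa$ of $\Gamma'$ such that, for every smooth
representation $V$ of $H$, the map $eV\to r_PV$ is injective and carries the
action of $u_a$ to that of $\kappa(a)a$.
\item There are a non-zero vector $v\in e\pi$ and a self-adjoint idempotent $e'$
in the Hecke algebra of $G$ such that $e'v=v$, and $e'u_av=0$ for all
$a\in\Gamma'\setminus\{1\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: choices.}
Let $y_0\in\WF(\pi)$ attain the maximum $r$, and put $M=M(\pr y_0)$, $A=A_M$.
The point $y_0$ is a limit of points of a maximal orbit, and the condition
$\dim[\f{a},y]\ge r$ is open. By \eqref{eq:sub}, there is $y$ in a maximal orbit
with $\xi:=\pr y\in\f{m}_\reg$ and $\dim[\f{a},y]=r$.

Let $\Gamma=\{\lambda(\varpi):\lambda\in X_*(A)\}$. The $A$-weights $\beta$ of
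the non-zero components $y_\beta$ of $y$ span a space of dimension $r$. Hence
there is a subgroup $\Gamma'\subset\Gamma$ of rank $r$ such that each
$a\in\Gamma'\setminus\{1\}$ has $|\beta(a)|\ne1$ for one of these $\beta$.
The norms of the corresponding components are constant on some neighborhood
$\mathcal{U}$ of $y$, and then
\begin{equation}\label{eq:wander}
\Ad(a)\mathcal{U}\cap\mathcal{U}=\emptyset\qquad(a\in\Gamma'\setminus\{1\}).
\end{equation}

The form $B(X,Y)=(\xi,[X,Y])$ is $A$-invariant, and it pairs the weight spaces
$\f{h}_\gamma$ and $\f{h}_{-\gamma}$ non-degenerately for $\gamma\ne0$.
Choose $\Lambda_\f{h}=\bigoplus\Lambda_\gamma$ so that $\Lambda_\gamma$ and
$\Lambda_{-\gamma}$ are $B$-dual for $\gamma\ne0$, and
$B(\Lambda_0,\Lambda_0)\subset\f{o}$.

For a parabolic subgroup $P'=MU'$, call $a\in\Gamma$ \emph{$P'$-dominant} if
$|\gamma(a)|\le1$ for the roots $\gamma$ in $\f{u}'$. These elements form a
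finitely generated monoid, and the finitely many monoids cover $\Gamma$.
Fix $P=MU$ and a basis $b_1,\dots,b_l$ of $\Gamma$ consisting of $P$-dominant
elements. Take $m_0\ge1$ so large that
$\Gamma_0=\{\prod b_i^{m_i}:|m_i|\le m_0\}$ contains generators of all the
monoids. Next take $k$ as in Lemma~\ref{howe} (1), and so large that
$\varpi^k\Lambda_\f{h}\subset\Ad(a)\Lambda_\f{h}\subset\varpi^{-k}\Lambda_\f{h}$
for $a\in\Gamma_0$. Finally let $n$ be large, and put
\[
t=\varpi^{-2n},\quad K=H_n,\quad K^+=H_{n+k},\quad
J=\exp\Big(\varpi^{n+k}\Lambda_0\oplus
\bigoplus_{\gamma\ne0}\varpi^{n-k}\Lambda_\gamma\Big).
\]
By \eqref{eq:ch}, $H_{n-k}/K^+$ is abelian, $J$ is a group, and
$\eta=\psi_{t\xi}$ is an $H_{n-k}$-invariant character of $K^+$ with
\begin{equation}\label{eq:comm}
\eta(e^Xe^Ye^{-X}e^{-Y})=\psi(tB(X,Y))\qquad(X,Y\in\varpi^{n-k}\Lambda_\f{h}).
\end{equation}
This pairing is non-degenerate on $J/K^+$.

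\emph{Step 2: the vector.}
By Lemma~\ref{howe} (1), the $\psi_{ty}$-eigenspace of $G_{n+k}$ in $\pi$ is
non-zero and $K$-stable. On it, $K^+$ acts by $\eta$, and $K$ acts by commuting
operators because of \eqref{eq:comm}. Take a $K$-eigenvector $v_0$ in it, with
character $\zeta_0$.
For $\gamma\ne0$, the map $X\mapsto\zeta_0(e^X)$ is a character of
$\varpi^n\Lambda_\gamma/\varpi^{n+k}\Lambda_\gamma$, since $\xi$ is orthogonal to
$\f{h}_{i\gamma}$ for all $i\ge1$. It is therefore of the form
$\psi(tB(Y,\cdot))$ with $Y\in\varpi^{n-k}\Lambda_{-\gamma}$.
By \eqref{eq:comm}, there is $g\in J$ such that $K$ acts on $v=gv_0$ by a
character $\zeta$ that extends $\eta$ and satisfies
\begin{equation}\label{eq:triv}
\zeta=1\text{ on }\exp(\varpi^n\Lambda_\gamma)\text{ for all }\gamma\ne0.
\end{equation}
The group $G_{n+k}$ acts on $v$ by the $K$-invariant character $\psi_{ty'}$,
where $y'=\Ad(g)y$. Let $e$ and $e'$ be the idempotents of $(K,\zeta)$ and
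$(G_{n+k},\psi_{ty'})$. They commute, and both fix $v$.

Suppose that $e'ae'\ne0$ with $a\in A$, and put $L=\varpi^{n+k}\Lambda$.
Then $\psi_{ty'}$ and $\psi_{t\Ad(a)y'}$ agree on $\exp(L\cap\Ad(a)L)$, so
$t(y'-\Ad(a)y')\in L^*+\Ad(a)L^*$. This means that $y'+\varpi^{n-k}\Lambda^*$
meets its image under $\Ad(a)$. For large $n$ this set lies in $\mathcal{U}$.
Hence \eqref{eq:wander} gives
\begin{equation}\label{eq:van}
e'(eae)v=e(e'ae')v=0\qquad(a\in\Gamma'\setminus\{1\}).
\end{equation}

\emph{Step 3: the operators.}
We write $x\sim x'$ if $x'\in\bb{C}^\times x$. We claim that
\begin{align}
(eae)(ebe)&=eabe&&\text{if $a$ and $b$ are dominant for the same $P'$},
\label{eq:dom}\\
(eae)(ebe)&\sim eabe&&\text{if }a,b\in\Gamma_0.\label{eq:small}
\end{align}
The first relation follows from \eqref{eq:triv} and the Iwahori factorization of
$K$: the element $a$ contracts $K\cap U'$, the element $b^{-1}$ contracts the
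opposite factor, and both centralize $M_n$.

For the second, consider the algebra of functions on $J$ that transform under
$K^+$ by $\eta^{-1}$. It is a full matrix algebra by the Stone--von Neumann
theorem. For $a\in\Gamma_0$, the image of $aKa^{-1}\cap J$ in $J/K^+$ is maximal
isotropic. The conjugate character $\zeta^a$ of $aKa^{-1}$ agrees with $\zeta$ on
$M_n$ and is trivial on the factors of non-zero weight; in particular it extends
$\eta$. So its restriction to $aKa^{-1}\cap J$ defines an orthogonal projection
$f_a$ of rank one in the matrix algebra.
The intersection of two of the groups $aKa^{-1}\cap J$ is generated by $K^+$ and
factors of non-zero weight. The two characters agree on it, and hence
$f_af_b\ne0$. For projections of rank one this implies $f_af_1f_b\sim f_af_b$.
Now $aea^{-1}=e_Mf_a$, where $e_M$ is the idempotent of $\zeta|_{M_n}$, and $e_M$
commutes with the matrix algebra by \eqref{eq:comm}. Therefore
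\[
eaebe=a\,e_Mf_{a^{-1}}f_1f_b\,b\sim a\,e_Mf_{a^{-1}}f_b\,b=eabe,
\]
which proves \eqref{eq:small}.

Since $(eb_ie)^*=eb_i^{-1}e$, \eqref{eq:small} shows that a positive multiple
$u_{b_i}$ of $eb_ie$ is unitary in $e\mathcal{H}e$. These elements commute by
\eqref{eq:dom}, so they extend to a homomorphism $u$ on $\Gamma$.
Induction on $\sum|m_i|$, using \eqref{eq:small}, gives $u_a\sim eae$ for
$a\in\Gamma_0$. Any $a\in\Gamma$ is a product of elements of $\Gamma_0$ that are
dominant for the same $P'$. Hence $u_a\sim eae$ for all $a\in\Gamma$ by
\eqref{eq:dom}. Together with \eqref{eq:van}, this proves (2).

\emph{Step 4: Jacquet modules.}
For $w\in eV$ and $P$-dominant $a$, the vector $eaw$ is the average of $aw$ over
$K\cap U$. Hence the map $eV\to r_PV$ carries $u_{b_i}$ to a fixed non-zero
multiple of $b_i$, and this defines $\kappa$.
If $w$ maps to zero, then its average over $a^{-1}(K\cap U)a$ vanishes for a
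sufficiently dominant $a$. Then $u_aw=0$, and so $w=0$. This proves (1).
\end{proof}

For the upper bound we compare Jacquet modules for $H$ with those for $G$.
A cocharacter $\lambda$ of $H$ defines a grading $\f{g}=\bigoplus_j\f{g}_j$.
Put
\[
N_\lambda=\exp\bigoplus_{j>0}\f{g}_j,\qquad U_\lambda=N_\lambda\cap H,\qquad
P_\lambda=Z_H(\lambda)U_\lambda.
\]
The space of coinvariants $\pi_{N_\lambda}$ has finite length under
$Z_G(\lambda)$. Hence
\begin{equation}\label{eq:poly}
\lambda(\varpi)\text{ satisfies a non-zero polynomial equation on }
\pi_{N_\lambda}.
\end{equation}
The groups $U_j=U_\lambda\exp\bigoplus_{i\ge j}\f{g}_i$ $(j\ge1)$ decrease from
$N_\lambda$ to $U_\lambda$, and are normalized by $M=Z_H(\lambda)$. Let $I_j$ be
the kernel of $\pi_{U_{j+1}}\to\pi_{U_j}$.

\begin{lem}\label{kernel}
\leavevmode
\begin{enumerate}
\item If $\lambda(\varpi)$ acts locally finitely on $I_j$, then $I_j=0$.
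\item Suppose that $A_M$ acts on $\f{g}_j$ by a single weight $\alpha$. There is a
constant $c$, depending only on $M$ and $\Lambda_\f{h}$, such that
$I_j^{M_n}\simeq I_j^{M_n}\otimes(\chi\circ\alpha)$ as $A_M$-modules whenever
$n>c$ and $\chi$ is a character of $F^\times$ trivial on $1+\varpi^{n-c}\f{o}$.
\end{enumerate}
\end{lem}

\begin{proof}
The vector group $E=U_j/U_{j+1}\simeq\f{g}_j/\f{h}_j$ acts smoothly on
$\pi_{U_{j+1}}$. By the Fourier transform, this space is a module over
$C_c^\infty(E^*)$, and $I_j=C_c^\infty(E^*\setminus\{0\})\,\pi_{U_{j+1}}$.
Thus every vector of $I_j$ has compact support in $E^*\setminus\{0\}$, and all
locally constant functions on $E^*\setminus\{0\}$ act on $I_j$, compatibly with
$M$.

(1) The element $\lambda(\varpi)$ acts on $E^*$ by $\varpi^{-j}$. So a non-zero
vector has infinitely many translates with disjoint supports.

(2) Fix a basis of $E^*=(\f{g}_\alpha/\f{h}_\alpha)^*$, and choose $c$ so that
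$M_n$ acts by matrices congruent to $1$ modulo $\varpi^{n-c}$. One constant
serves for all the weights $\alpha$. For $x\ne0$, let $\ell(x)$ be the first
coordinate of $x$ of maximal absolute value. Then $\ell(sx)=s\ell(x)$ for
$s\in F^\times$, and $\ell(mx)\in\ell(x)(1+\varpi^{n-c}\f{o})$ for $m\in M_n$.
Multiplication by $\chi\circ\ell$ is therefore an automorphism $T$ of $I_j$ that
commutes with $M_n$ and satisfies $aT=\chi(\alpha(a))Ta$ for $a\in A_M$.
\end{proof}

Put $d=\dalg(\pi|_H)$. By a \emph{family} on a Levi subgroup $M$ we mean a closed
irreducible subvariety $Z$ of dimension $d$ in a cuspidal component of
$\Omega(M)$, such that $\iota(Z)\subset\Supp(\pi|_H)$.
Families exist by Fact~\ref{bern}.
We fix $M$ of the least dimension among the Levi subgroups carrying a family,
put $A=A_M$, and take $\Lambda_\f{h}$ graded by $A$.
A family has \emph{level $n$} if its members have non-zero $M_n$-fixed vectors.
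Let $c$ be as in Lemma~\ref{kernel}.

\begin{prop}\label{twist}
Let $Z$ be a family on $M$ of level $n>c$, and let $\alpha_1,\dots,\alpha_k$ be
algebraic characters of $A$, where $0\le k<d$. Then there is a weight $\alpha$ of
$A$ in $\f{g}$, outside the rational span of the $\alpha_i$, with the following
property. For every character $\chi$ of $F^\times$ trivial on
$1+\varpi^{n-c}\f{o}$, there is a family $Z'$ on $M$ of level $n$ such that
$\omega(Z')=\omega(Z)\cdot(\chi\circ\alpha)$.
\end{prop}

\begin{proof}
The variety $Y=\omega(Z)$ is closed and irreducible of dimension $d$.
Let $C\subset X_*(A)\otimes\bb{Q}$ be spanned by the cocharacters $\lambda$ for
which $\omega_\tau(\lambda(\varpi))$ is constant on $Z$. Then
$\dim C^\perp\ge d>k$. Choose a cocharacter $\lambda_0\ne0$ in $C^\perp$ on which
all the $\alpha_i$ vanish. Note that $\lambda_0\notin C$.

We first find a suitable parabolic subgroup. For $P$ with Levi factor $M$, let
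$Z_P$ be the set of $\tau\in Z$ such that some irreducible subquotient of
$\pi|_H$ embeds in $i_P\tau$. Then $Z_P\subset\Supp r_P\pi$ by Frobenius
reciprocity, and $Z=\bigcup_PZ_P$ by Fact~\ref{bern} (2).
So some $Z_P$ is \emph{large}, in the sense that it is not covered by countably
many proper closed subvarieties of $Z$.
Write $P=P_{\lambda_1}$, where $\lambda_1\in X_*(A)$ takes distinct values on the
weights of $A$ in $\f{g}$. Put $\lambda=N\lambda_0+\lambda_1$ with $N\gg0$, so
that $\lambda$ orders the weights lexicographically by $(\lambda_0,\lambda_1)$.
If a root $\gamma$ separates $P$ from $P_\lambda$, then
$\langle\gamma,\lambda_0\rangle\ne0$, and therefore $\gamma^\vee\notin C$.
Applying Lemma~\ref{wall} along a minimal gallery, we get
$i_P\tau\simeq i_{P_\lambda}\tau$ outside a proper closed subset of $Z$.
Hence $Z_{P_\lambda}$ is large too, and so $Z\subset\Supp r_{P_\lambda}\pi$.
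It follows that
\[
Y\subset\supp\,(r_{P_\lambda}\pi)^{M_n}.
\]

Now use the groups $U_j$ attached to $\lambda$, and twist all coinvariants by
$\delta_{P_\lambda}^{-1/2}$. There is $j_0\ge1$ such that
$\langle\alpha,\lambda\rangle\ge j_0$ holds exactly for the weights with
$\langle\alpha,\lambda_0\rangle>0$. Thus $\pi_{U_{j_0}}$ is a quotient of
$\pi_{N_{\lambda_0}}$. By \eqref{eq:poly} and $\lambda_0\notin C$, the variety
$Y$ is not contained in $\supp\,(\pi_{U_{j_0}})^{M_n}$.
Hence $Y\subset\supp I_j^{M_n}$ for some $j\ge j_0$.
Let $\alpha$ be the weight of $A$ on $\f{g}_j$. It lies outside the span of the
$\alpha_i$, because $\langle\alpha,\lambda_0\rangle>0$.
By Lemma~\ref{kernel} (2),
\[
Y':=Y\cdot(\chi\circ\alpha)\subset\supp I_j^{M_n}
\subset\supp\,(r_{P_\lambda}\pi)^{M_n}.
\]

Consequently $Y'\subset\mathcal{Z}(w)$ for some $w\in(r_{P_\lambda}\pi)^{M_n}$.
Let $V$ be the representation of $M$ generated by $w$. By \eqref{eq:zero}, $Y'$
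lies in the closure of $\omega(Z')$ for an irreducible component $Z'$ of
$\Supp V$. Thus $\dim Z'\ge d$, and equality holds because
$\iota(Z')\subset\Supp(\pi|_H)$. If $Z'$ were not in a cuspidal component, it
would be the image of a family on a smaller Levi subgroup. So $Z'$ is a family on
$M$, and $\omega(Z')=Y'$. Its members are quotients of $V$ by
Fact~\ref{bern} (3), so it has level $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $r=\rk_H(\pi)$.

$\dalg\ge r$.\enspace
Take the data of Proposition~\ref{lower}. The vectors $u_av$ $(a\in\Gamma')$ are
linearly independent, as one sees by applying the operators $e'u_b^{-1}$.
So the image of $v$ in $r_P\pi$ has zero annihilator in $\bb{C}[\Gamma']$.
By \eqref{eq:zero}, $\Supp r_P\pi$ contains a variety of dimension at least $r$.
The same is true of $\Supp(\pi|_H)$ by Fact~\ref{bern} (1) and (4).

$\dalg\le r$.\enspace
Let $d$, $M$, $A$ and $c$ be as in Proposition~\ref{twist}, and fix a family
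$Z_0$ on $M$. Fix $t_1,\dots,t_d\in\varpi^c\f{o}$, and put $n=6l$ and $m=4l$ with
$l$ large. Then $Z_0$ has level $n$, and its central characters are trivial on
$A\cap H_m$. Choose characters $\chi_i$ of $F^\times$ with
$\chi_i(e^s)=\psi(\varpi^{-n}t_is)$ for $s$ in a fixed small ideal.
They are trivial on $1+\varpi^{n-c}\f{o}$.

Apply Proposition~\ref{twist} $d$ times, with $\chi_1,\dots,\chi_d$ in turn.
We obtain linearly independent weights $\alpha_1,\dots,\alpha_d$ and a member
$\tau$ of a family of level $n$, such that
$\omega_\tau=\prod_i\chi_i\circ\alpha_i$ on $A\cap H_m$.
By Fact~\ref{bern} (2), $\tau$ is a quotient of $r_P\sigma$ for some $P=MU$ and
some irreducible subquotient $\sigma$ of $\pi|_H$.
By Jacquet's lemma, $\sigma^{H_n}$ maps onto $\tau^{M_n}\ne0$.
The characters of the abelian group $H_m/H_n$ are the $\psi_{\varpi^{-n}\xi}$ with
$\xi\in\Lambda_\f{h}^*$. Take an eigenvector in $\sigma^{H_n}$ with non-zero image
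in $\tau$, and let $\xi_l$ be its parameter. Looking at the actions of
$U\cap H_m$ and $A\cap H_m$, we find that, modulo $\varpi^{n-m}\f{o}$,
\[
(\xi_l,X)\equiv0\quad(X\in\Lambda_\f{h}\cap\f{u}),\qquad
(\xi_l,X)\equiv\sum_it_i\,d\alpha_i(X)\quad(X\in\Lambda_\f{h}\cap\f{a}).
\]
The character $\psi_{\varpi^{-n}\xi_l}$ of the compact group $H_m$ also occurs in
$\pi$. Since $n$ is even, Lemma~\ref{howe} (2) gives
$\xi_l\in\pr(\WF(\pi))+\varpi^{n-m}\Lambda_\f{h}^*$.

Let $l\to\infty$ along a subsequence for which $P$ and the $\alpha_i$ are constant
and $\xi_l$ converges. The limit lies in
$(\f{m}+\f{u})\cap\overline{\pr(\WF(\pi))}$. Its $\f{m}$-component $\xi$ is a
limit of its $A$-conjugates. Hence $\xi\in\f{m}\cap\overline{\pr(\WF(\pi))}$, and
$(\xi,\cdot)|_\f{a}=\sum_it_i\,d\alpha_i$.

We have shown that each $(t_i)\in(\varpi^c\f{o})^d$ is sent, by one of finitely
many injective linear maps $F^d\to\f{a}^*$, into the finite union of subspaces
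given by Lemma~\ref{geom}. Finitely many proper subspaces cannot cover
$(\varpi^c\f{o})^d$, so $d\le r$.

For the rest of the proof, suppose that $\pi$ is unitary.

$\dan\le\dalg$.\enspace
Decompose $w\in\pi$ as $\int w_\sigma\,d\mu(\sigma)$. An element of the Bernstein
center that annihilates $w$ vanishes at $\cs(\sigma)$ for almost every $\sigma$
with $w_\sigma\ne0$. Countably many such elements suffice to define the zero set
of the annihilator, and $\pi$ is dense in $\widehat\pi$ and has a countable basis.
Hence $\Supp(\pi|_H)$ carries $\cs_*\mu$.

$\dan\ge r$.\enspace
Take again the data of Proposition~\ref{lower}. We have
$\langle u_av,v\rangle=\langle e'u_av,v\rangle=0$ for $a\ne1$. So the spectral
measure of $v$ for $\Gamma'$ is a Haar measure on the compact torus
$T\subset\op{Hom}(\Gamma',\bb{C}^\times)\simeq(\bb{C}^\times)^r$.
It is also the integral of the spectral measures of the components $v_\sigma$.
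By Proposition~\ref{lower} (1) and Fact~\ref{bern} (4), the eigenvalues of $u$ on
the finite-dimensional space $e\sigma$ lie in
$\kappa\cdot\omega(\iota^{-1}(\cs\sigma))|_{\Gamma'}$.
If $\cs_*\mu$ were carried by a set of dimension less than $r$, the Haar measure
would be carried by countably many proper subvarieties of $(\bb{C}^\times)^r$.
This is impossible, since each of them meets $T$ in a null set.
\end{proof}

\section{Discrete Decomposability}\label{sec:dd}

Let $H^{\mathrm{is}}$ be the normal algebraic subgroup of $H$ generated by its
split tori, and put $H'=H^{\mathrm{is}}\cdot Z_G(H^{\mathrm{is}})^\circ$.
This is a connected reductive group containing $H$.
Conditions (iii) and (iv) below are modeled on Kitagawa's criteria for real
groups \cite{Ki26}.

\begin{thm}[criterion]\label{dd}
The following five conditions on an irreducible smooth representation $\pi$ of
$G$ are equivalent:
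\begin{enumerate}
\item[{\rm(i)}] $\pi|_H$ is discretely decomposable.
\item[{\rm(ii)}] $\rk_H(\pi)=0$.
\item[{\rm(iii)}] No non-zero element of $\WF(\pi)\cap\f{h}^\perp$ is contracted
to $0$ by a cocharacter of $H$.
\item[{\rm(iv)}] $\pi|_{H'}$ is admissible.
\item[{\rm(v)}] The map $\pi_{U_\lambda}\to\pi_{N_\lambda}$ is bijective for every
cocharacter $\lambda$ of $H$.
\end{enumerate}
If $\pi$ is unitary, they are also equivalent to each of the following:
\begin{enumerate}
\item[{\rm(vi)}] $\widehat\pi|_H$ is a Hilbert direct sum of irreducible
representations.
\item[{\rm(vii)}] $\pi|_H$ is an algebraic direct sum of irreducible
representations.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (i), (ii) and (vi) is the case of dimension zero in
Theorem~\ref{main}. Unitary representations of finite length are semisimple,
which gives (i) $\Leftrightarrow$ (vii).

Put $\mathcal{C}=\WF(\pi)\cap\f{h}^\perp$. We use a limit argument, as in
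\cite{Ki26}. Suppose that $x\in\mathcal{C}$ is not fixed by a maximal split torus
$S$ of $H$. Choose $\lambda\in X_*(S)$ separating the weights, so that the lowest
component $x_j$ of $x$ has $j<0$. Then $s^{-j}\Ad(\lambda(s))x\to x_j$ as $s\to0$
through squares, and hence $x_j\in\mathcal{C}$.
So (iii) holds if and only if $H^{\mathrm{is}}$ fixes $\mathcal{C}$ pointwise.
If (iii) fails, then $\mathcal{C}$ contains a vector $x\ne0$ of weight
$\alpha\ne0$ for some $S$.

(ii) $\Rightarrow$ (iii)\enspace
Suppose that such an $x$ exists, and let $\f{h}_x$ be its centralizer in $\f{h}$.
For $X\in\f{g}$ we have $s^{-1}\pr(\Ad(e^{sX})x)\to\pr[X,x]$ as $s\to0$ through
squares. Hence
\begin{equation}\label{eq:tan}
\f{h}\cap\f{h}_x^\perp=\pr[\f{g},x]\subset\overline{\pr(\WF(\pi))}.
\end{equation}
Define $\xi\in\f{s}$ by $(\xi,\cdot)|_\f{s}=d\alpha$. We claim that
$\xi\perp\f{h}_x$. The algebra $\f{h}_x$ is $S$-stable, and its components of
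non-zero weight are orthogonal to $\f{s}$. Write $Z_H(S)=S\cdot M^1$ with $M^1$
anisotropic, so that $\f{s}\perp\f{m}^1$. Suppose that $X+Y\in\f{h}_x$ with
$X\in\f{s}$ and $Y\in\f{m}^1$. Then $Y$ belongs to the Lie algebra of the
stabilizer of the line $Fx$ in $M^1$. This stabilizer contains no non-trivial
split torus, so its identity component has no non-trivial character over $F$.
Thus $[Y,x]=0$, whence $d\alpha(X)=0$ and $(\xi,X+Y)=0$. This proves the claim.
By \eqref{eq:tan} and Lemma~\ref{geom} for $M=Z_H(S)$, we get $\rk_H(\pi)>0$.

(iii) $\Rightarrow$ (iv)\enspace
By the above, $\mathcal{C}\subset\f{h}'$. Hence
$\WF(\pi)\cap\f{h}'^\perp\subset\f{h}'\cap\f{h}'^\perp=\{0\}$, and
Lemma~\ref{howe} (3) applies to $H'$.

(iv) $\Rightarrow$ (v)\enspace
A finitely generated admissible representation has finite length, so $\pi|_{H'}$
is discretely decomposable. A cocharacter $\lambda$ of $H$ takes values in
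$H^{\mathrm{is}}$, and therefore $N_\lambda\cap H'=U_\lambda$. It follows that
$\lambda(\varpi)$ acts locally finitely on $\pi_{U_\lambda}$, and all the $I_j$
vanish by Lemma~\ref{kernel} (1).

(v) $\Rightarrow$ (i)\enspace
For $P=MU$, the cocharacters $\lambda$ of $A_M$ with $P_\lambda=P$ generate
$X_*(A_M)$. By \eqref{eq:poly}, $A_M$ acts locally finitely on $r_P\pi$. So the
supercuspidal subquotients of $r_P\pi$ have countably many central characters.
By Fact~\ref{bern} (1) and (2), $\Supp(\pi|_H)$ is countable.
\end{proof}

Let $\theta$ be an involution of $G$ and $H=(G^\theta)^\circ$. We may take the
form to be $\theta$-invariant, and then $\f{h}^\perp$ is the $(-1)$-eigenspace
$\f{q}$ of $\theta$.

\begin{cor}[symmetric pairs]\label{sym}
For a symmetric pair $(G,H)$, the restriction $\pi|_H$ is discretely decomposable
if and only if it is admissible, if and only if $\WF(\pi)\cap\f{q}=\{0\}$.
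\end{cor}

\begin{proof}
A non-zero nilpotent element of $\f{q}$ belongs to an $\f{sl}_2$-triple whose
neutral element lies in $\f{h}$, so it is contracted by a cocharacter of $H$.
Thus (iii) says that $\WF(\pi)\cap\f{q}=\{0\}$. This implies admissibility by
Lemma~\ref{howe} (3), and admissibility implies (i).
\end{proof}

Condition (v) shows that a discretely decomposable restriction of a supercuspidal
representation has only supercuspidal constituents. There is a global version of
this.

\begin{cor}[cusp forms]
Let $H\subset G$ be connected reductive groups over a number field $k$ with
ad\`ele ring $\bb{A}$. Let $\Pi$ be a $G(\bb{A})$-stable space of smooth cusp
forms that is isotypic of type $\pi$ at a finite place $v$. If $\pi|_{H(k_v)}$ is
discretely decomposable, then for every $\varphi\in\Pi$ the constant terms of
$\varphi|_{H(\bb{A})}$ along all proper parabolic $k$-subgroups vanish.
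\end{cor}

\begin{proof}
Such a parabolic subgroup is $P_\lambda$ for a cocharacter $\lambda$ over $k$.
Write $U=U_\lambda$ and $N=N_\lambda\ne1$. Regard the invariant probability
measure $m$ of $U(k)\backslash U(\bb{A})$ as a measure on the compact space
$N(k)\backslash N(\bb{A})$. The functional $\varphi\mapsto m(\varphi)$ on $\Pi$ is
$U(k_v)$-invariant, hence $N(k_v)$-invariant by (v).
Average $m$ over an increasing sequence of compact subgroups exhausting $N(k_v)$,
and let $m'$ be a weak limit point. Then $m'(\varphi)=m(\varphi)$, and $m'$ is
$N(k_v)$-invariant. Since $N(k)N(k_v)$ is dense in $N(\bb{A})$, the measure $m'$
is the invariant one. So $m(\varphi)=0$ by cuspidality. The same applies to all
translates of $\varphi$.
\end{proof}

\section{Classification}\label{sec:class}

In the last two sections, $G$ is simply connected, absolutely almost simple and
isotropic. Let $\beta$ be the highest root with respect to a maximal split torus
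of $G$. The letter $D$ denotes a central division algebra over $F$, possibly $F$
itself.

\begin{lem}\label{min}
Suppose that $G$ is of type $B_n$ $(n\ge3)$, $D_n$ $(n\ge4)$ or of exceptional
type, or that $G=SL_n(D)$ with $n\ge3$. Then $\f{g}_\beta\setminus\{0\}$ lies in a
single $G$-orbit $\bb{O}_{\min}$, and $\bb{O}_{\min}\subset\WF(\pi)$ for every
infinite-dimensional irreducible $\pi$. Outside type $A$, $\bb{O}_{\min}$ is the
set of $F$-points of the minimal nilpotent orbit over $\overline F$.
\end{lem}

\begin{proof}
For $SL_n(D)$, the elements $\op{diag}(a,a^{-1},1,\dots,1)$ act transitively on
$\f{g}_\beta\setminus\{0\}\simeq D^\times$.
In the other types, the absolute highest root is a fundamental weight, and its
vertex is circled in every index that occurs over $F$ \cite{Ti}.
Hence $\f{g}_\beta$ is spanned by a long root vector. Its stabilizer is an
extension of a simply connected semisimple group by a unipotent group, and has
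trivial Galois cohomology by Kneser's theorem \cite[Theorem 6.4]{PR}.
So the $F$-points of its geometric orbit form one $G$-orbit.

By Lemma~\ref{howe} (3), $\WF(\pi)\ne\{0\}$. Since $\f{g}$ is simple, $\WF(\pi)$
spans $\f{g}$, so it has an element with non-zero component in $\f{g}_\beta$.
The limit argument in the proof of Theorem~\ref{dd} shows that this component
belongs to $\WF(\pi)$.
\end{proof}

We call an irreducible representation $\pi_{\min}$ \emph{minimal} if
$\WF(\pi_{\min})=\bb{O}_{\min}\cup\{0\}$. Unitary minimal representations exist,
for example, when $G$ is split of type $D$ or $E$ and $p$ is odd; see
\cite{KS,GS}. By Theorem~\ref{main} and Lemma~\ref{min},
\begin{equation}\label{eq:least}
\dalg(\pi_{\min}|_H)\le\dalg(\pi|_H)
\end{equation}
for every reductive subgroup $H$ and every infinite-dimensional irreducible $\pi$.

\begin{thm}[classification]\label{class}
Suppose that $G$ is of type $D_n$ $(n\ge4)$ or $E_n$, and has a minimal
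representation $\pi_{\min}$. For a symmetric pair $(G,H)$ with $H\ne G$, the
following three conditions are equivalent:
\begin{enumerate}
\item[{\rm(i)}] Some infinite-dimensional irreducible representation of $G$ is
discretely decomposable under $H$.
\item[{\rm(ii)}] $\pi_{\min}|_H$ is admissible.
\item[{\rm(iii)}] One of the following holds.
\begin{enumerate}
\item[{\rm(a)}] Over $\overline F$, the pair $(\f{g},\f{h})$ is
$(\f{so}_{2n},\f{so}_{2n-1})$ or $(\f{e}_6,\f{f}_4)$.
\item[{\rm(b)}] The connected center of $H$ is a one-dimensional anisotropic torus.
\item[{\rm(c)}] $H$ is semisimple, and the highest weight of
$\f{q}\otimes\overline F$ is non-zero at a vertex that is not circled in the Tits
index of $H$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq:least} and Corollary~\ref{sym}, both (i) and (ii) are equivalent to
$\bb{O}_{\min}\cap\f{q}=\emptyset$.
Let $X$ be the intersection of $\f{q}\otimes\overline F$ with the geometric
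minimal orbit. We have to decide whether $X$ has an $F$-point.
Identify $\overline F$ with $\bb{C}$, and the pair with the complexification of a
Cartan decomposition. By \cite[Proposition 2.2, Lemma 2.3, Corollary 5.9]{KO},
$X$ is empty exactly in case (a). Otherwise it is the union of the orbits of
highest weight vectors in the irreducible summands of $\f{q}\otimes\overline F$.
Assume that we are not in case (a).

Suppose that $H$ is not semisimple. Its connected center is then a
one-dimensional torus, which acts by opposite characters on the two summands.
If this torus is anisotropic, the Galois group interchanges the summands, and $X$
has no $F$-point. If it is split, it defines a grading
$\f{g}=\f{q}_-\oplus\f{h}\oplus\f{q}_+$ over $F$, and $\f{q}_+$ contains
$\f{g}_\beta$ for a suitable maximal split torus and positive system.

Suppose that $H$ is semisimple. Then $\f{q}$ is absolutely irreducible, and the
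image of $X$ in $\bb{P}(\f{q})$ is the variety of parabolic subgroups of $H$ of
the type defined by the highest weight. It has an $F$-point if and only if all the
vertices at which this weight is non-zero are circled.
\end{proof}

\begin{rem}
Condition (c) holds if $H$ is semisimple with an anisotropic simple factor,
because every simple factor acts non-trivially on $\f{q}$. It fails if $H$ is
quasi-split. Thus a factor $SL_1(D)$, with $D$ the quaternion division algebra,
has the same effect as the factor $\f{su}(2)$ in the real pair
$(\f{e}_{8(8)},\f{e}_{7(-5)}\oplus\f{su}(2))$ of \cite[Table 1]{KO}.
\end{rem}

\section{Discretely Decomposable Tensor Products}\label{sec:tensor}

For real simple groups, a tensor product of two infinite-dimensional irreducible
representations is discretely decomposable only in the Hermitian case
\cite[Theorem 6.1]{KO}. The $p$-adic answer is as follows.

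\begin{thm}\label{tensor}
Let $G$ be simply connected, absolutely almost simple and isotropic.
\begin{enumerate}
\item For irreducible smooth representations $\pi_1$ and $\pi_2$ of $G$, the
tensor product $\pi_1\otimes\pi_2$ is discretely decomposable if and only if
$\WF(\pi_1)\cap(-\WF(\pi_2))=\{0\}$. It is then admissible.
\item This happens for some infinite-dimensional $\pi_1$ and $\pi_2$ if and only
if $G$ is one of the following: $SL_2(D)$, a symplectic group, the special unitary
group of a Hermitian space over a quadratic extension of $F$, or the isometry
group of a Hermitian space over the quaternion division algebra.
For these groups, $\pi_1$ and $\pi_2$ can be taken to be unitary.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Apply Corollary~\ref{sym} to the pair $(G\times G,\op{diag}G)$, for which
$\f{q}=\{(x,-x)\}$, and use $\WF(\pi_1\boxtimes\pi_2)=\WF(\pi_1)\times\WF(\pi_2)$.

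(2) By \cite{Ti}, the groups that are not listed are exactly those of
Lemma~\ref{min}. For them, both wave front sets contain $\f{g}_\beta$, so the
condition in (1) fails. It remains to construct examples for the listed groups.

Let $G=SL_2(D)$. Take a quadratic character $\chi\ne1$ of $F^\times$, and let
$\Pi$ be the representation of $GL_2(D)$ unitarily induced from
$1\otimes(\chi\circ\op{Nrd})$. It is irreducible \cite{Ta}, and hence isomorphic
to its twist by $\chi\circ\op{Nrd}$. So it splits as $\Pi^+\oplus\Pi^-$ on the
kernel of $\chi\circ\op{Nrd}$. Choose irreducible $G$-subrepresentations
$\pi^\pm\subset\Pi^\pm$. They are infinite-dimensional, because $\Pi|_G$ is a
finite sum of conjugate irreducible representations.
Let $U\simeq D$ be the unipotent radical of a minimal parabolic subgroup.
By the Bruhat decomposition, the twisted coinvariants $\Pi_{U,\phi}$ are
one-dimensional for every character $\phi\ne1$ of $U$. Hence
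$\pi^+_{U,\phi}=0$ or $\pi^-_{U,\phi}=0$.
Put $\pi_1=\pi^+$, and let $\pi_2$ be the complex conjugate of $\pi^-$. Then
$(\pi_1)_{U,\phi}\otimes(\pi_2)_{U,\phi^{-1}}=0$ for all $\phi\ne1$. This says that
$U\times U$ acts trivially on $(\pi_1\otimes\pi_2)_{\op{diag}U}$, which is
condition (v) of Theorem~\ref{dd}.

In the other three cases we use dual pairs. Let $W$ be the space defining $G$.
Choose an anisotropic space $V=V_1\oplus V_2$ of the opposite symmetry type, with
$\dim V_i=2$ if $W$ is symplectic and $\dim V_i=1$ otherwise. Such spaces exist
over every $p$-adic field \cite[Chapitre 1]{MVW}.
For $V'=V_1$, $V_2$ or $V$, the metaplectic cover splits over $G$ \cite{Ku}, and
the Weil representation gives a smooth unitary representation $\mathcal{S}_{V'}$
of $G$. All finite-dimensional smooth representations of $G$ are trivial, so the
splittings are unique and
$\mathcal{S}_V\simeq\mathcal{S}_{V_1}\otimes\mathcal{S}_{V_2}$.
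The Jacquet module of $\mathcal{S}_{V'}$ for a maximal parabolic subgroup has a
filtration indexed by the dimensions of isotropic subspaces of $V'$
\cite[Chapitre 3, IV.5]{MVW}. Since $V'$ is anisotropic, only one term is present,
and the split center of the Levi factor acts on it by a character.
By transitivity, $A_M$ acts locally finitely on $r_P\mathcal{S}_{V'}$ for every
$P=MU$. As in the proof of (v) $\Rightarrow$ (i) in Theorem~\ref{dd}, it follows
that $\mathcal{S}_{V'}$ is discretely decomposable, hence a direct sum of
irreducible representations.
The group $G$ acts non-trivially on $\mathcal{S}_{V_i}$, so there is an
infinite-dimensional irreducible summand $\pi_i$. Then
$\pi_1\otimes\pi_2\subset\mathcal{S}_V$ is discretely decomposable.
\end{proof}

\end{document}
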